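\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Uu}{\mathbb U}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ff}{\mathcal F}
\newcommand{\G}{\Gamma}
\newcommand{\Gi}{\Gamma_\infty}
\newcommand{\std}[1]{\widehat{#1}}
\newcommand{\tv}[1]{\langle #1\rangle}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ACVF}{\mathrm{ACVF}}
\newcommand{\summary}[1]{{\small\noindent\textbf{Summary.} #1\par}\medskip}

\title{Retractions to skeleta by lifting the toric homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

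\begin{document}

\begin{abstract}
Hrushovski and Loeser proved that the stable completion of a definable subset of a quasi-projective variety over a valued field has a definable deformation retraction to a piecewise linear skeleton. We give a short proof of their theorem, with all seven of its complements, over an arbitrary valued field. We map the variety quasi-finitely to a projective space in such a way that the standard toric homotopy lifts uniquely. The skeleton is the preimage of the set of monomial points. The main new point is that all the discs at which lifting can fail meet a single hypersurface avoiding the center of projection.
\end{abstract}

\maketitle

\section{Introduction}

The non-archimedean projective space has an explicit deformation retraction. One multiplies each coordinate in turn by a generic element of a growing disc around $1$, and arrives at a monomial valuation. Homotopies of this kind go back to Berkovich \cite{Ber90,Ber99}, and Thuillier used them for toroidal varieties \cite{Thu}. There the variety, or a model of it, is assumed to have toric charts.

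Hrushovski and Loeser \cite{HL} treated an arbitrary quasi-projective variety $V$. They introduced the space $\std V$ of stably dominated types, a definable counterpart of the Berkovich analytification. Their main result, \cite[Theorem 11.1.1]{HL}, retracts $\std V$ onto a subspace described by linear inequalities in the value group. Our purpose is to deduce that theorem from the toric homotopy alone. For $V$ projective of pure dimension $n$, we construct a finite morphism $\Phi:V\to\Pp^n$ along which the toric homotopy lifts uniquely. The general statement, with its complements, follows quickly.

The proof in \cite{HL} fibers a blow-up of $V$ in curves, maps these to lines, and enlarges discs in the lines until they meet a divisor. The divisor must meet every disc above which a lifted path can split. Nothing in its construction makes it finite over the base, so the resulting homotopy is continuous only on part of the space. An inflation homotopy is needed to enter that part, and a tropical homotopy is needed to make the composite fix its image. Continuity is checked by criteria involving doubly valued fields. The later accounts and variants that we know, such as \cite{Duc16} and \cite{Wel}, keep this architecture.

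We show that for a suitable center of projection the divisor \emph{can} be taken finite over the base (Proposition~\ref{key}). The reason is that, away from the discriminant, splitting persists under infinitesimal changes of the line. This leaves enough room to make an equation of the divisor monic. We then take this equation as a new coordinate, so that the divisor becomes a coordinate hyperplane. No blow-up, inflation homotopy or tropical homotopy is required. Continuity is proved only once, as a consequence of unique path lifting (Proposition~\ref{continuity}). We also do without doubly valued fields, definable compactness in $\std V$, and the structure theory of $\G$-internal sets.

From \cite{HL} we assume only the setting in which the theorem is stated. Several ideas are nevertheless taken from that work, and reproved in the form we need: the induction through a fibration in curves, the use of Riemann--Roch to obtain definability \cite[\S7.1]{HL}, the detection of branching by counting preimages \cite[\S7.4]{HL}, and the passage to a Galois cover of the base \cite[\S\S6.3--6.4]{HL}. Pushing a bad locus into a standard one by composing with self-maps of projective space is Belyi's device \cite{Bel}, used in higher dimension by Kedlaya \cite{Ked}. Ducros proved that preimages of the monomial skeleton are piecewise linear \cite{Duc12}; see also \cite{DHLY}. We do not use those results.

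Section~\ref{s:prelim} lists what we use from the model theory of valued fields. Section~\ref{s:finite} contains the elementary topology of finite morphisms. In Section~\ref{s:cont} we give a condition on paths under which the toric homotopy lifts. Section~\ref{s:branch} locates the discs where this condition can fail. The main theorem is stated and proved in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

\summary{We fix the setting in \ref{ss:conv} and \ref{ss:hat}. In \ref{ss:trop} we introduce tropical maps, through which all topological questions will be moved to the value group.}

\subsection{Valued fields}\label{ss:conv}

Let $\Uu$ be a large saturated model of $\ACVF$, with valuation $\val$, valuation ring $\Oo$ and value group $\G$. Set $\Gi=\G\cup\{\infty\}$. Points are $\Uu$-points unless we say otherwise. Types over $\Uu$ are realized in a much larger saturated extension $\Uu'$. The base field $F$ is a small subfield of $\Uu$, possibly finite or trivially valued. Its perfect hull lies in its definable closure, so we assume that $F$ is perfect. Varieties are reduced but need not be irreducible. A \emph{form} is a homogeneous polynomial. For a tuple $x$ we write $\val x=\min_i\val x_i$.

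We use three facts about $\ACVF$.
\begin{enumerate}
\item[(A)] It eliminates quantifiers in the language with sorts for the field and for $\Gi$, and its completions are given by the characteristic and the residue characteristic. In particular $\G$ is stably embedded and o-minimal \cite[\S2.1]{HHM06}.
\item[(B)] A definable type is stably dominated if and only if every definable function to $\Gi$ is constant on it. Such a type is generically stable \cite[10.7, 10.8, 10.16]{HHM08}. Hence two such types which are definable over a set $C$ and agree over $C$ are equal \cite[Proposition 3.2]{HP}.
\item[(C)] If $M$ is a model and $r\in\G$, every imaginary element algebraic over $M\cup\{r\}$ is definable over $M\cup\{r\}$ \cite[Lemma 3.4.12]{HHM06}.
\end{enumerate}

Being saturated, the ordered group $\G$ can be expanded to a real closed field. Then $[0,\infty]$ is semi-algebraically homeomorphic to $[0,1]$. We use this only to quote standard facts about semi-algebraic subsets of $[0,\infty]^m$: projections of closed sets are closed, disjoint closed sets have disjoint open semi-algebraic neighborhoods, and intervals are semi-algebraically connected.

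\subsection{The stable completion}\label{ss:hat}

We recall the definitions of \cite[Chapter 3]{HL}. For a definable set $X$, the pro-definable set $\std X$ consists of the stably dominated definable types on $X$, coded by their definitions. It contains $X$ as the set of \emph{simple} points. A definable function $X\to\Gi^m$ has a value at each point of $\std X$. For a variety $V$, the topology of $\std V$ is the coarsest one for which $\std U$ is open and $\val g$ is continuous on it, whenever $g$ is a regular function over $\Uu$ on a Zariski open set $U$. For $X\subset V\times\Gi^\ell$, the set $\std X$ is a subspace of $\std V\times\Gi^\ell$.

A map $h:X\to\std V$ is pro-definable over $F$ when, for each formula $\varphi(v,b)$, the set of $(x,b)$ with $\varphi(v,b)\in h(x)$ is $F$-definable. It then has a pro-definable \emph{canonical extension} $\std X\to\std V$, also written $h$: a formula belongs to $h(p)$ when $p$ contains the condition on $x$ that it belong to $h(x)$. Canonical extension is compatible with composition.

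Let $f:V\to U$ be finite, and let $c$ realize $p\in\std U$. The type over $\Uu$ of a point of $f^{-1}(c)$ is definable, since its type over $\Uu(c)$ is isolated. It is stably dominated, since an algebraic extension does not enlarge a divisible value group. So the fiber $f^{-1}(p)\subset\std V$ is the set of orbits of $\Aut(\Uu'/\Uu(c))$ on the finite set $f^{-1}(c)$.

The set $V^\#$ of \emph{strongly stably dominated} points consists of those $p\in\std V$ for which, with $c\models p$, the extension $\Uu(c)/\Uu$ has the same transcendence degree as its residue extension. This agrees with the definition in \cite{HL}, which asks that the type of $c$ be isolated over the base model together with the residue field of its extension. Indeed, let $a$ lift a residual transcendence basis. The type of $a$ is isolated by its residue, hence so is that of $c$ if $c$ is algebraic over $\Uu(a)$. Conversely an isolated type is realized in the model $\Uu(a)^\alg$, which bounds the transcendence degree of $c$. For $X\subset V\times\Gi^\ell$ we have $X^\#=\std X\cap(V^\#\times\Gi^\ell)$.

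\subsection{Tropical maps}\label{ss:trop}

For a form $P$ of degree $d$ on $\Pp^N$, put
\[
\tv P(z)=\val P(z)-d\val z .
\]
Let $V$ be projective. A \emph{tropical map} $V\to[0,\infty]^m$ is a finite tuple of functions $\tv P\circ\iota$, where $\iota:V\to\Pp^N$ is a morphism and $P$ has coefficients in $\Oo$. It is defined over a field $E$ if the $\iota$ and the $P$ are. We rescale forms without comment to make their coefficients integral.

Tropical maps are continuous on $\std V$. Since a regular function is locally a quotient of forms, the functions $\tv P$ for any one embedding $V\subset\Pp^N$ generate the topology of $\std V$. By (A) they also separate its points.

\begin{lem}\label{factor}
Let $V\subset\Pp^N$ be projective over a field $E$, and let $D\subset V\times\Gi^m$ be definable over $E\cup\G$. There is a tuple $\tau$ of functions $\tv P$, with $P$ over $E$, such that the fiber $D_v$ depends only on $\tau(v)$.
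\end{lem}

\begin{proof}
On the locus where $\val z_i=\val z$, quantifier elimination describes $D$ in terms of the $\Gi$-variables and finitely many functions $\val(P/z_i^{\deg P})=\tv P$. Take all these functions, together with the $\tv{z_i}$.
\end{proof}

If $c$ realizes $p\in\std V$, then $\tau(c)$ has coordinates in $\Gi$, so it equals $\tau(v)$ for some $v\in V$. Thus \emph{the fiber of $D$ at a realization of $p$ is also its fiber at some simple point}. We refer to this as \emph{transfer}.

\begin{lem}\label{stationary}
Let $V\subset\Pp^N$ be projective over a small model $M$. Two distinct points of $\std V$ which are definable over $M\cup\G$ are separated by some $\tv P$ with $P$ over $M$.
\end{lem}

\begin{proof}
Otherwise they agree over $M\cup\G$ by Lemma~\ref{factor}, contrary to (B).
\end{proof}

The next lemma is a form of the closedness theorem of Bieri and Groves \cite{BG}.

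\begin{lem}\label{closed}
The image of a projective variety $V$ under a tropical map $\tau$ is closed.
\end{lem}

\begin{proof}
We may suppose that $V$ lies in a product of projective spaces and that the $\iota$ are projections. For equations and forms of given degrees the assertion is first order. By (A) it suffices to prove it in a model $K$ with value group $\mathbb R$. Suppose $\tau(v_j)\to\alpha$, and choose coordinates for $v_j$ with valuation $0$ in each factor. The limit of $P\mapsto\val P(v_j)$ along a nonprincipal ultrafilter is a valuation on the polynomial ring, with values in $\mathbb R\cup\{\infty\}$. It defines a point of $V$ over a valued extension of $K$ at which $\tau=\alpha$. By (A) there is such a point over $K$.
\end{proof}

\section{Finite morphisms}\label{s:finite}

\summary{The fibers of a finite morphism vary upper semicontinuously on stable completions (\ref{ss:proper}). For coverings of projective space they vary continuously (\ref{ss:cover}).}

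\subsection{Properness}\label{ss:proper}

\begin{lem}\label{proper}
Let $f:V\to U$ be a finite morphism of projective varieties, with $U\subset\Pp^N$.
\begin{enumerate}
\item For every tropical map $g$ on $V$ there are a tuple $\tau$ of functions $\tv P$ on $U$ and a closed definable set $Z\subset[0,\infty]^k\times[0,\infty]^m$ such that $g(f^{-1}(p))=Z_{\tau(p)}$ for all $p\in\std U$.
\item An open subset $O$ of $\std V$ containing $f^{-1}(p)$ contains $f^{-1}(p')$ for all $p'$ near $p$.
\item Let $T\subset\Gi^j$ be definable, $c:T\to\std U$ continuous and pro-definable, and $g$ a tropical map which is injective on each $f^{-1}(c(t))$. Let $\gamma:T\to\std V$ be any map with $f\gamma=c$. If $g\gamma$ is continuous and definable, then $\gamma$ is continuous and pro-definable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{factor}, choose $\tau$ such that $g(f^{-1}(u))$ depends only on $\tau(u)$. The set $Z=(\tau f,g)(V)$ is closed by Lemma~\ref{closed}. The formula holds at simple points, hence everywhere by transfer.

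(2) The fiber being finite, we may shrink $O$ to a set $g^{-1}(N)$ with $g$ tropical and $N$ open and definable. The projection of $\{(\alpha,\beta)\in Z:\beta\notin N\}$ to $[0,\infty]^k$ is closed and omits $\tau(p)$. So it omits $\tau(p')$ for $p'$ near $p$.

(3) Let $O$ be an open neighborhood of $\gamma(t)$. Choose a closed neighborhood $N$ of $g\gamma(t)$ containing no other value of $g$ on $f^{-1}(c(t))$. Then $O\cup\{g\notin N\}$ is open and contains this fiber. By (2) it contains $\gamma(t')$ for $t'$ near $t$. Also $g\gamma(t')\in N$, so $\gamma(t')\in O$. Finally, a formula $\varphi(v)$ belongs to $\gamma(t)$ if and only if $c(t)$ contains the formula $\exists v\,(f(v)=u\wedge g(v)=g\gamma(t)\wedge\varphi(v))$. This gives pro-definability, uniformly in any parameters.
\end{proof}

\subsection{Coverings}\label{ss:cover}

A \emph{covering} is a finite morphism $f:V\to\Pp^n$ with $V$ of pure dimension $n$. Let $g$ be a regular function on the preimage of a standard chart $\Aa^n$. The image of $(f,g)$ is a hypersurface in $\Aa^{n+1}$, finite over $\Aa^n$. So there is a polynomial $\chi_g(a,T)$, monic in $T$, whose roots for each $a$ are exactly the values of $g$ on $f^{-1}(a)$.

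\begin{lem}\label{open}
A covering induces an open map $\std V\to\std{\Pp^n}$.
\end{lem}

\begin{proof}
Let $O$ be an open neighborhood of $q$, and work above a chart containing $p=f(q)$. Any two points of $f^{-1}(p)$ are separated by the valuation of a regular function. Adding a nonzero constant of large valuation, we can make this valuation finite on the whole fiber. A suitable product of powers of these functions is a function $g$ with $\val g$ finite and injective on the fiber. Choose $\alpha<\val g(q)<\beta$ so that $[\alpha,\beta]$ contains no other value of $\val g$ on the fiber.

Write $\chi_g=\sum a_iT^i$. The finite values of $\val g$ on $f^{-1}(p')$ are the break points of the concave function $s\mapsto\min_i(\val a_i(p')+is)$. Having a break point in $(\alpha,\beta)$ is a strict inequality between the values at $\alpha$, $\beta$ and their midpoint, so it is an open condition on $p'$. Thus for $p'$ near $p$ some point above $p'$ has $\val g\in(\alpha,\beta)$. By Lemma~\ref{proper}(2), applied to $O\cup\{\val g\notin[\alpha,\beta]\}$, that point lies in $O$.
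\end{proof}

\section{Continuity of lifted homotopies}\label{s:cont}

\summary{We define the toric homotopy in \ref{ss:toric}. In \ref{ss:paths} we consider paths whose lifts may merge but never split. In \ref{ss:adapted} we show that this condition, imposed on each trajectory separately, gives a deformation retraction.}

\subsection{The toric homotopy}\label{ss:toric}

Let $I=I_n\subset[0,\infty]^n$ be the set of tuples of the form $(\infty,\dots,\infty,s,0,\dots,0)$. It is a generalized interval made of $n$ copies of $[0,\infty]$. We order it by $\preceq$ from $i_I=(\infty,\dots,\infty)$ to $e_I=(0,\dots,0)$. On its \emph{first segment} the last coordinate falls from $\infty$ to $0$. The rest is $I_{n-1}\times\{0\}$.

For $t\in I$ and $a\in\Pp^n$, let $\sigma(t,a)$ be the type of
\[
[a_0:a_1(1+z_1):\dots:a_n(1+z_n)],
\]
where $z$ carries the Gauss valuation $\val\sum c_\beta z^\beta=\min_\beta(\val c_\beta+\beta\cdot t)$, with $0\cdot\infty=0$. Extend $\sigma$ canonically to $I\times\std{\Pp^n}$. Given a form $P$, write $P(x_0,x_1(1+z_1),\dots,x_n(1+z_n))=\sum_\beta P_\beta(x)z^\beta$. Since the $1+z_i$ are units,
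\begin{equation}\label{e:sigma}
\tv P(\sigma(t,p))=\min_\beta\bigl(\tv{P_\beta}(p)+\beta\cdot t\bigr).
\end{equation}
Hence $\sigma$ is continuous. If $(z,z')$ is a Gauss pair with parameters $s,s'\ge0$, then $(1+z)(1+z')-1$ is Gauss with parameter $\min(s,s')$. Therefore
\begin{equation}\label{e:semi}
\sigma(t',\sigma(t,p))=\sigma(t\vee t',p),
\end{equation}
where $t\vee t'$ is the later of the two times.

The final point $\sigma(e_I,p)$ is the monomial point given by $\tv{\sum c_\beta x^\beta}=\min_\beta(\val c_\beta+\beta\cdot\alpha)$, where $\alpha_i=\tv{x_i}(p)$. We denote the set of monomial points by $S_n$. The functions $\tv{x_i}$ identify it homeomorphically with $\{\alpha\in[0,\infty]^{n+1}:\min\alpha_i=0\}$, and $S_n=\sigma(e_I,\Pp^n)$. We call $\sigma(\cdot,p)$ the \emph{trajectory} of $p$.

\subsection{Lifting paths}\label{ss:paths}

A \emph{path} is a continuous pro-definable map defined on a closed subinterval of $I$. A path with finitely many values is constant, as one sees by composing with a tropical map that separates them.

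\begin{defn}
A covering $f$ is \emph{confluent} over a path $c$ in $\std{\Pp^n}$ if there are finitely many paths $\gamma_1,\dots,\gamma_k$ in $\std V$ such that
\begin{enumerate}
\item $f^{-1}(c(t))=\{\gamma_1(t),\dots,\gamma_k(t)\}$ for all $t$;
\item if $\gamma_i(t)=\gamma_j(t)$, then $\gamma_i(t')=\gamma_j(t')$ for all $t'\succeq t$.
\end{enumerate}
\end{defn}

Confluence over two consecutive paths implies confluence over their concatenation.

\begin{lem}\label{unique}
In this situation fix a time $t_1$, and put $K=\{i:\gamma_i(t_1)=\gamma_1(t_1)\}$. There is a tropical map $g$ such that
\[
g\gamma_i(t)\ne g\gamma_j(t)\qquad\text{for all } i\in K,\ j\notin K,\ t\preceq t_1 .
\]
Moreover, every path lifting $c$ is one of the $\gamma_i$, and is thus determined by its initial point.
\end{lem}

\begin{proof}
Let $M$ be a small model over which everything is defined. For each $t\preceq t_1$ the points $\gamma_i(t)$ and $\gamma_j(t)$ are distinct by (2). By Lemma~\ref{stationary}, some tropical map over $M$ gives the inequalities at $t$. By compactness finitely many such maps suffice for all $t$, and we combine them.

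Let $\gamma$ be a lift with the same initial point as $\gamma_1$. The times $t\preceq t_1$ are split into two disjoint closed definable sets, according as $g\gamma(t)$ is some $g\gamma_i(t)$ with $i\in K$ or with $i\notin K$. The first contains the initial time, hence also $t_1$. So $\gamma(t_1)=\gamma_1(t_1)$, and $t_1$ was arbitrary.
\end{proof}

\subsection{Adapted coverings}\label{ss:adapted}

\begin{defn}\label{d:adapted}
Let $\Phi:V\to\Pp^n$ be a covering and $\xi$ a tropical map on $V$, both over $F$. We say that $\Phi$ is \emph{adapted} to $\xi$ if the following hold.
\begin{enumerate}
\item[(a)] $\Phi$ is confluent over the trajectory of every simple point, and $\xi$ is constant along the lifts.
\item[(b)] The map $H:I\times V\to\std V$, where $H(\cdot,v)$ is the lift starting at $v$, is pro-definable over $F$.
\item[(c)] Some tropical map over $F^\alg$ is injective on $\Phi^{-1}(S_n)$.
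\end{enumerate}
\end{defn}

\begin{prop}\label{continuity}
Let $\Phi$ be adapted to $\xi$. The canonical extension $H:I\times\std V\to\std V$ is continuous, lifts $\sigma$, preserves $\xi$, and satisfies
\begin{equation}\label{e:semiH}
H(t',H(t,q))=H(t\vee t',q).
\end{equation}
It is a deformation retraction onto $\Sigma=\Phi^{-1}(S_n)$, and $\Sigma=H(e_I,V)$. The set $\Sigma$ is pro-definably homeomorphic over $F$ to a definable subset of $\Gi^w$, for a finite $F$-definable set $w$.
\end{prop}

\begin{proof}
Lifting $\sigma$ and preserving $\xi$ pass to the canonical extension. Let $q\in\std V$ and let $g$ be tropical. By transfer, $gH(\cdot,q)=gH(\cdot,v)$ for some simple $v$. Hence $H(\cdot,q)$ is a path, and it starts at $q$.

For $v$ simple, $t'\mapsto H(t',H(t,v))$ is therefore a path, lying above $\sigma(t\vee t',\Phi(v))$ by \eqref{e:semi}. For $t'\preceq t$ it stays in a finite fiber, so it is constant. For $t'\succeq t$ it equals $H(t',v)$ by Lemma~\ref{unique}. This proves \eqref{e:semiH} for simple points, hence for all points.

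Next, $\Phi$ is confluent over the trajectory of any $p\in\std{\Pp^n}$, with lifts $H(\cdot,q)$ for $q\in\Phi^{-1}(p)$. Condition (2) follows from \eqref{e:semiH}. For (1), the equality
\[
g\bigl(\Phi^{-1}(\sigma(t,p))\bigr)=\{gH(t,q):\Phi(q)=p\}
\]
holds for simple $p$, so for all $p$ by transfer. It remains to take $g$ injective on $\Phi^{-1}(\sigma(t,p))$.

We now prove continuity at $(t_1,q)$. Put $p=\Phi(q)$ and $\gamma_1=H(\cdot,q)$, and take $K$ and $g$ from Lemma~\ref{unique}. Its inequalities persist on a closed initial segment $J$ of $I$ which is a neighborhood of $t_1$. The graphs of the $g\gamma_i|_J$ for $i\in K$, and those for $i\notin K$, form two disjoint closed subsets of $J\times[0,\infty]^m$. Choose disjoint open semi-algebraic neighborhoods $N$ and $N'$ of them.

By Lemma~\ref{proper}(1) and \eqref{e:sigma}, there are a tropical map $\tau$ on $\Pp^n$ and a closed definable set $Z$ such that
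\[
g\bigl(\Phi^{-1}(\sigma(t,p'))\bigr)=Z_{t,\tau(p')}\qquad\text{for all $t$ and $p'$.}
\]
The set of $(t,\alpha,\beta)\in Z$ with $t\in J$ and $(t,\beta)\notin N\cup N'$ is closed. Its projection to the variable $\alpha$ is closed and omits $\tau(p)$. So for $q'$ near $q$ the graph of $gH(\cdot,q')|_J$ lies in $N\cup N'$. This graph starts in $N$, as $g$ is continuous, and it is connected. Hence it lies in $N$.

Let $O$ be an open neighborhood of $H(t_1,q)$. Choose a neighborhood $J'$ of $t_1$ and an open set $B$ containing the $g\gamma_j(t_1)$, $j\notin K$, with $J'\times B\subset N'$. The open set $O\cup g^{-1}(B)$ contains the fiber above $\sigma(t_1,p)$. By Lemma~\ref{proper}(2) it contains $H(t,q')$ for $(t,q')$ near $(t_1,q)$. We have just excluded $gH(t,q')\in B$. So $H(t,q')\in O$, and $H$ is continuous.

Points of $S_n$ have constant trajectories, so $H$ fixes $\Sigma$ at all times. As $S_n=\sigma(e_I,\Pp^n)$, confluence gives $\Sigma=H(e_I,V)$.

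By (c) and Lemma~\ref{factor}, finitely many functions $\tv P$ with $P$ over $F^\alg$ separate the points of $\Sigma$. Add the conjugate forms and the functions $\tv{x_i}\circ\Phi$. We obtain an $F$-definable tropical map $\rho:V\to\Gi^w$, with $w$ finite and $F$-definable, which is injective on $\Sigma$. The set $\rho(\Sigma)=\rho H(e_I,V)$ is definable. The inverse map $\rho(\Sigma)\to\Sigma$ lifts the continuous map $\rho(\Sigma)\to S_n$ given by the coordinates $\tv{x_i}$. So it is continuous and pro-definable by Lemma~\ref{proper}(3).
\end{proof}

\section{Branching discs}\label{s:branch}

\summary{In \ref{ss:sep} we separate the points above a disc. In \ref{ss:branch} we define branching discs and show that each contains an algebraic point. The heart of the paper is \ref{ss:key}, where one hypersurface avoiding the center of projection is made to meet them all. In \ref{ss:first} we lift the first segment of the toric homotopy.}

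Throughout this section $n\ge1$, $f:V\to\Pp^n$ is a covering over $F$ with $V\subset\Pp^N$, and $\xi$ is a tropical map on $V$ over $F$. We write points of $\Pp^n$ as $[x:y]$ with $x=(x_0,\dots,x_{n-1})$, and put $o=[0:1]$.

A \emph{disc} is a set $b=B(y,r)=\{y':\val(y'-y)\ge r\}$ with $r\in\Gi$. For $x\ne0$, let $[x:b]$ be the type of $[x:y']$ for $y'$ generic in $b$. Put
\[
\Ff(x,b)=f^{-1}[x:b],\qquad \nu(x,b)=|\Ff(x,b)| .
\]
A property holds for $b'$ \emph{slightly larger} than $b$ if, for some $r_0<r$, it holds for all $b'=B(y,r')$ with $r_0<r'<r$.

\subsection{The points above a disc}\label{ss:sep}

\begin{lem}\label{RR}
There is an integer $m$ such that the functions $\tv P$ with $\deg P=m$ separate the points of every $\Ff(x,b)$. Consequently $\nu$ is $F$-definable, and for $g$ in a definable family of maps $V\to\Gi^k$, injectivity of $g$ on $\Ff(x,b)$ is a definable condition.
\end{lem}

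\begin{proof}
Let $m/2$ be an integer bounding the degrees of the irreducible components of the preimages of lines. Take $q\ne q'$ in $\Ff(x,b)$. Their Zariski closures are points or irreducible curves of degree at most $m/2$, so they are cut out set-theoretically by forms of degree $m$. We may thus assume that both closures are the same curve $C$, of degree $k$. Then $q$ and $q'$ are distinct valuations on $\Uu(C)$. The normalization of $C$ has genus at most $\gamma=(k-1)(k-2)/2$.

The group $\Uu(C)^\times$ is generated by functions with at most $\gamma+1$ poles. Indeed, if $\varphi$ has more poles, choose an effective divisor $D$ of degree $\gamma+1$ contained in its polar divisor, and a zero $z$ of $\varphi$. By Riemann--Roch there is $\psi\ne0$ with $\operatorname{div}\psi\ge z-D$, and $\varphi/\psi$ has fewer poles than $\varphi$. So some $\varphi$ with at most $\gamma+1$ poles has different valuations at $q$ and $q'$.

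Let $L$ be the space of restrictions to $C$ of forms of degree $m$. Projecting birationally to a plane curve of degree $k$ gives $\dim L\ge mk+1-\gamma$. Both $L$ and $\varphi L$ consist of sections of one line bundle of degree at most $mk+\gamma+1$ on the normalization, so they lie in a space of dimension at most $mk+\gamma+2$. Since $mk>3\gamma$, they intersect nontrivially. Thus $\varphi=P/P'$ with $P,P'$ of degree $m$, and one of $\tv P,\tv{P'}$ separates $q$ from $q'$.

The generic type of $b$ is definable uniformly in $b$, so the finite set $g(\Ff(x,b))$ is uniformly definable. Now $\nu$ is bounded, and $\nu(x,b)\ge j$ if and only if some tuple of $j^2$ functions $\tv P$ of degree $m$ takes at least $j$ values on $\Ff(x,b)$. The last assertions follow.
\end{proof}

\begin{lem}\label{rational}
Let $E\supset F$ be a small algebraically closed field containing $x$ and $y$. For every $r$, the points of $\Ff(x,B(y,r))$ are separated by functions $\tv P$ with $P$ over $E$.
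\end{lem}

\begin{proof}
If $r=\infty$ these points are $E$-rational, so let $r$ be finite. Suppose first that $E$ is nontrivially valued, hence a model. The finitely many points in question are permuted by $\Aut(\Uu/E,r)$. By (C) they are definable over $E\cup\{r\}$, and Lemma~\ref{stationary} applies.

If $E$ is trivially valued, choose $t\ne0$ with $\val t\notin\Qq r$, and put $M=E(t)^\alg$. Its residue field is $E$. So any form over $M$ can be written $P=\sum m_jP_j$, with the $P_j$ over $E$ and the $m_j\in M$ of distinct valuations. At a point of the fiber the $\tv{P_j}$ take values in $\Qq r\cup\{\infty\}$. The nonzero terms thus have distinct valuations, and $\tv P=\min_j(\val m_j+\tv{P_j})$. As forms over $M$ separate the fiber, so do forms over $E$.
\end{proof}

\subsection{Algebraic points in branching discs}\label{ss:branch}

\begin{defn}
The pair $(x,b)$ is \emph{non-branching} for $(f,\xi)$ if, for $b'$ slightly larger than $b$,
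\[
\nu(x,b')\le\nu(x,b)\qquad\text{and}\qquad\xi(\Ff(x,b'))=\xi(\Ff(x,b)).
\]
Otherwise it is \emph{branching}, and $b$ is called a branching disc.
\end{defn}

By Lemma~\ref{RR} this is an $F$-definable condition. It is unchanged when $x$ and $b$ are multiplied by the same scalar.

\begin{lem}\label{algebraic}
If $(x,b)$ is branching, there is a form $Q$ over $F$ such that $Q(x,\cdot)$ is a nonzero polynomial with a zero in $b$.
\end{lem}

\begin{proof}
Scale so that some $x_i=1$, and put $E=F(x)^\alg$. It suffices to show that $b=B(y,r)$ meets $E$. Suppose not. By saturation a slightly larger disc $b'=B(y,r')$ also misses $E$. For each $e\in E$ the function $\val(y'-e)$ is then constant on $b'$. By (A), all $y'\in b'(\Uu')$ have the same type over $E\cup\G$. In particular $\xi(f^{-1}[x:y'])$ does not depend on $y'$, whence $\xi(\Ff(x,b'))=\xi(\Ff(x,b))$. Likewise $\nu(x,B(y',r))=\nu(x,b)$ for all $y'\in b'$.

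Choose a small model $M$ containing $E,y,r,r'$ over which the points of $\Ff(x,b')$ have distinct restrictions. Let $y_1\in\Uu$ be generic in $b'$ over $M$, and let $y_2\in\Uu'$ be generic in $B(y_1,r)$ over $\Uu$. As $r>r'$, the element $y_2$ is still generic in $b'$ over $M$. So the points of $f^{-1}[x:y_2]$ realize $\nu(x,b')$ types over $M$, and at least as many over $\Uu$. Hence
\[
\nu(x,b')\le\nu(x,B(y_1,r))=\nu(x,b),
\]
and $(x,b)$ is non-branching.
\end{proof}

\subsection{A divisor finite over the base}\label{ss:key}

Choose a dense open subset $V_0$ of $V$, defined over $F$, on which each of the forms and homogeneous coordinates entering into $\xi$ is locally either zero or invertible. Call $a\in\Pp^n$ \emph{regular} for $f$ if $f^{-1}(a)$ lies in $V_0$ and has the largest possible number of points. We use this term for points in any algebraically closed extension of $F$.

\begin{lem}\label{reduction}
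The regular points form a dense Zariski open set. Let $R$ be a valuation ring of $\Uu'$ containing $F$ and $\Oo(\Uu')$. Suppose that $a,a'\in\Pp^n(\Uu')$ have the same reduction $\bar a$ modulo the maximal ideal of $R$, and that $\bar a$ is regular. Then having the same reduction defines a bijection $f^{-1}(a)\to f^{-1}(a')$, and this bijection preserves $\xi$.
\end{lem}

\begin{proof}
Given any point $\bar a$, choose a regular function $g$ over $F^\alg$, above a chart containing $\bar a$, which is injective on $f^{-1}(\bar a)$. The number of distinct roots of $\chi_g(a,\cdot)$ is lower semicontinuous in $a$. Hence so is $|f^{-1}(a)|$, and the first assertion follows.

The roots of $\chi_g(a,\cdot)$ reduce onto those of $\chi_g(\bar a,\cdot)$. So the reduction map $f^{-1}(a)\to f^{-1}(\bar a)$ is onto, and it is bijective by maximality. The same holds for $a'$. If $v,v'$ have the same reduction in $V_0$, then $\xi$ is computed at both from valuations of functions which are zero or invertible near that reduction. For an invertible one $\varphi$, the ratio $\varphi(v)/\varphi(v')$ reduces to $1$, so it has valuation $0$.
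\end{proof}

\begin{lem}\label{center}
There is a finite morphism $\phi:\Pp^n\to\Pp^n$ over $F$ such that $o$ is regular for $\phi f$.
\end{lem}

\begin{proof}
If $F$ is infinite, a linear change of coordinates suffices. Let $F$ be finite. In the chart $y=1$, choose a nonzero $D\in F[x]$ vanishing at the non-regular points. Let $k>\deg D$ be a power of the characteristic. For $0\le i<n$ choose $\psi_i\in F[T]$ monic and irreducible of degree $k^{i+1}$. The polynomials $\psi_i(x_i)^{k^{n-1-i}}$ all have degree $k^n$, and define a finite endomorphism $\phi$ of $\Pp^n$.

Its general fiber has at most $\prod\deg\psi_i$ points, and its fiber over $o$, given by $\psi_i(x_i)=0$, has exactly that many. At each point of the latter, $x_i$ has degree $k$ over $F(x_0,\dots,x_{i-1})$ for every $i$. So $D\ne0$ there, and the point is regular for $f$. Hence $o$ is regular for $\phi f$.
\end{proof}

\begin{prop}\label{key}
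Assume that $o$ is regular for $f$. There is a form $P$ over $F$ of positive degree, with $P(o)\ne0$, such that $P(x,\cdot)$ has a zero in $b$ for every branching pair $(x,b)$.
\end{prop}

\begin{proof}
It suffices to find such a form for one branching pair $(x,b)$. Indeed, finitely many forms then serve for all pairs by compactness, and we take their product.

Choose a form $\Delta$ over $F\cap\Oo$ which is divisible by $y$, vanishes at the non-regular points, and has $\Delta(o)\ne0$. If $\Delta(x,\cdot)$ has a zero in $b=B(y,r)$ we are done, so assume it has none. In particular $0\notin b$. Scale so that $\val(x,y)=0$; then $r>\val y\ge0$. On $b$, and on slightly larger discs, $\val y'$ is constant and $\val\Delta(x,y')$ has a constant finite value $\delta\ge0$.

Let $C$ be the convex subgroup of the value group of $\Uu'$ generated by $\delta$ and $\val F^\times$. Let $R$ be the corresponding coarsening of the valuation ring, with maximal ideal $\mathfrak m=\{z:\val z>C\}$. For $y'$ in $b$ or in a slightly larger disc, $\Delta(x,y')$ is a unit of $R$. So $[x:y']$ has regular reduction modulo $\mathfrak m$. Note that the bijections of Lemma~\ref{reduction} commute with the automorphisms of $\Uu'$ over $\Uu$ which fix $a$ and $a'$.

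\smallskip\noindent\emph{Step 1: $r\in C$, and $x\not\equiv0\bmod\mathfrak m$.}
Otherwise all the points $[x:y']$, for $y'$ in $b$ or in a slightly larger disc, have the same reduction as $[x:y]$. Then $f^{-1}[x:y']$ is in equivariant bijection with $f^{-1}[x:y]$, whose points are defined over $\Uu$. So all these discs have $\nu=|f^{-1}[x:y]|$, and the same set of values of $\xi$. This contradicts branching. As $r>0$, we also learn that $C\ne0$.

\smallskip\noindent\emph{Step 2: a form which has a zero in $b$ and is not infinitesimal on $b$.}
Let $E$ be a maximal subfield of $R\cap\Uu$ containing $F$. It is algebraically closed, since $R$ is integrally closed. It maps onto the residue field of $R\cap\Uu$, since an element with residue transcendental over $E$ would generate a larger subfield. Choose $x'\in E^n$ with $x'\equiv x\bmod\mathfrak m$. Then $x'\ne0$. Apply Lemma~\ref{reduction} to $[x:y']$ and $[x':y']$, with $y'$ generic in $b$ or in a slightly larger disc. It shows that replacing $x$ by $x'$ changes neither $\nu$ nor the values of $\xi$. So $(x',b)$ is branching.

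By Lemma~\ref{algebraic} there is a form $Q$ over $F$ such that $Q(x',\cdot)$ is nonzero and has a zero $y_0\in b$. For a polynomial $\varphi$ in one variable, write $\val_b\varphi$ for its generic valuation on $b$. Both $y_0$ and the Taylor coefficients $Q_j$ of $Q(x',\cdot)$ at $y_0$ lie in $E$, and nonzero elements of $E$ have valuation in $C$. As $r\in C$,
\[
\mu:=\val_bQ(x',\cdot)=\min_j(\val Q_j+jr)\in C .
\]
Every polynomial $\varphi$ with $\val_b(\varphi-Q(x',\cdot))>\mu$ has $\val_b\varphi=\mu<\val\varphi(y_0)$. Its valuation is thus not constant on $b$, so it has a zero there. This applies to $\varphi=Q(x,\cdot)$, because the difference has coefficients in $\mathfrak m$ and $b\subset\Oo$. Hence $Q(x,\cdot)$ has a zero in $b$, and $\val_bQ(x,\cdot)=\mu$.

\smallskip\noindent\emph{Step 3: making it nonzero at $o$.}
If $Q(o)\ne0$, take $P=Q$. Suppose $Q(o)=0$. Since $\mu\in C$ and $C\ne0$, there are $c\in F^\times$ and an integer $k$ with $\val c+k\delta>\mu$ and $k\deg\Delta\ge\deg Q$. Let $z$ be one of the homogeneous coordinates with valuation $0$ on $\{x\}\times b$, and put
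\[
P=z^{\,k\deg\Delta-\deg Q}\,Q+c\,\Delta^k .
\]
Then $P(o)=c\Delta(o)^k\ne0$. On $b$ the first term has a zero and has generic valuation $\mu$, while the second has valuation greater than $\mu$. As in Step 2, $P(x,\cdot)$ has a zero in $b$.
\end{proof}

\begin{lem}\label{compose}
Let $\phi[x:y]=[Q(x):P(x,y)]$ be a finite endomorphism of $\Pp^n$ over $F$, where $Q$ is a tuple of forms in $x$ alone. Suppose that $P(x,\cdot)$ has a zero in $b$ for every branching pair $(x,b)$ of $(f,\xi)$. Then every branching disc of $(\phi f,\xi)$ contains $0$.
\end{lem}

\begin{proof}
Fix $\bar x\ne0$ and a disc $\bar b$ not containing $0$. The preimage under $\phi$ of the affine line $[\bar x:*]$ is a finite disjoint union of lines $[x:*]$ with $Q(x)=\bar x$. On each of them $\phi$ is the nonconstant polynomial $P(x,\cdot)$.

A nonconstant polynomial with Taylor coefficients $P_j$ at $y$ maps $B(y,r)$ onto the disc with center $P_0$ and radius $\min_{j\ge1}(\val P_j+jr)$. This radius is an increasing homeomorphic function of $r\in\Gi$. The preimage of a disc is the union of the finitely many discs mapping onto it, and the preimages of its generic type are their generic types.

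So $\phi^{-1}[\bar x:\bar b]$ consists of finitely many points $[x:b]$, all non-branching by hypothesis. For $\bar b'$ slightly larger than $\bar b$, the set $\phi^{-1}[\bar x:\bar b']$ is obtained by replacing each $b$ with one slightly larger disc. Add up the inequalities for $\nu$, and take the union of the sets of values of $\xi$.
\end{proof}

\subsection{Lifting the first segment}\label{ss:first}

\begin{lem}\label{first}
Suppose that every branching disc of $(f,\xi)$ contains $0$. Then conditions \textup{(a)} and \textup{(b)} of Definition~\ref{d:adapted} hold for $f$ on the first segment of $I$.
\end{lem}

\begin{proof}
On this segment the trajectory of $[x:y]$ is constant if $x=0$ or $y=0$, and its lifts are constant. Otherwise it is $c(t)=[x:B(y,\val y+t)]$, with $t$ falling from $\infty$ to $0$. For $t>0$ this disc omits $0$, so it is non-branching.

By Lemmas~\ref{RR} and~\ref{rational} and compactness, one tropical map $g$ is injective on all the fibers $f^{-1}(c(t))$. By Lemma~\ref{proper}, the definable set $Z=\{(t,g(q)):f(q)=c(t)\}$ is closed, and the lifts of $c$ correspond to its continuous definable sections. By o-minimality we can cut $[0,\infty]$ at finitely many points so that over each open piece $Z$ is a disjoint union of continuous sections. These extend continuously to the endpoints.

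Let $t$ be an endpoint of a piece. By Lemma~\ref{open}, every point of $Z_t$ is the limit of a section over that piece. If the piece comes after $t$, it carries at most $|Z_t|$ sections, because $c(t)$ is non-branching. So exactly one section leaves each point of $Z_t$. Starting from $Z_\infty$, we therefore get finitely many lifts which fill $Z$ and never separate once they have met. This is confluence. Along a lift $\xi$ is continuous and piecewise affine, and just after any $t>0$ it takes only finitely many values. So it is constant.

For each $v$ above such a point $[x:y]$, the lift starting at $v$ is determined by a pair $(g,\beta)$. Here $g$ is a tropical map injective on the fibers above $c$, and $\beta$ is a continuous definable section of $Z$ starting at $g(v)$. By Lemma~\ref{unique}, every such pair gives the same lift. When $(g,\beta)$ ranges over an $F$-definable family, these conditions on $(v,g,\beta)$ are $F$-definable by Lemma~\ref{RR}. By compactness finitely many families suffice for all $v$. The formula in the proof of Lemma~\ref{proper}(3) now gives (b).
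\end{proof}

\section{The main theorem}\label{s:main}

\summary{The theorem is stated in \ref{ss:statement}, together with the existence of adapted coverings. The latter is proved by induction in \ref{ss:prep} and \ref{ss:base}. The former is deduced from it in \ref{ss:end}.}

\subsection{Statement}\label{ss:statement}

A deformation retraction is continuous and pro-definable, starts at the identity, and fixes its final image at all times. An iso-definable set is one in pro-definable bijection with a definable set.

\begin{thm}[Hrushovski--Loeser {\cite[Theorem 11.1.1]{HL}}]\label{main}
Let $A$ be a base set consisting of a valued field $F$ and of elements of $\G$. Let $V$ be a quasi-projective variety over $F$, and $X$ an $A$-definable subset of $V\times\Gi^\ell$. There is a deformation retraction $h:I\times\std X\to\std X$, defined over $A$, whose image $\Upsilon$ is iso-definable and definably homeomorphic to a definable subset of $\Gi^w$, with $w$ a finite $A$-definable set. All of the following can be arranged at once.
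\begin{enumerate}
\item Finitely many given $A$-definable functions $\xi_i:X\to\Gi$ are preserved by $h$. In particular, so are finitely many given $A$-definable subsets of $X$.
\item $h$ commutes with a given finite algebraic group $G$ acting on $V$ and preserving $X$.
\item If $\ell=0$, then $h$ preserves $\std U\cap\std X$ for every Zariski open $U\subset V$.
\item $h(e_I,h(t,x))=h(e_I,x)$ for all $t$ and $x$.
\item $h(I\times X^\#)\subset X^\#$.
\item $h(e_I,X)=\Upsilon$.
\item If $\ell=0$ and $X=V$, then $\Upsilon\cap\std{W_i}$ has pure dimension $\dim W_i$, for finitely many given closed irreducible subvarieties $W_i$ of $V$.
\end{enumerate}
\end{thm}

The proof gives $I=I_n$ with $n=\dim V$. It rests on the following result.

\begin{thm}\label{adapted}
Let $f:V\to\Pp^n$ be a covering and $\xi$ a tropical map on $V$, both over $F$. There is a finite morphism $\phi:\Pp^n\to\Pp^n$ over $F$ such that $\phi f$ is adapted to $\xi$.
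\end{thm}

\subsection{Proof of Theorem~\ref{adapted}: preparation}\label{ss:prep}

We argue by induction on $n$. For $n=0$ the interval is a point, and linear forms over $F^\alg$ separate the finite set $V$. Let $n\ge1$. By Lemma~\ref{center} we may assume that $o$ is regular. Take $P$ from Proposition~\ref{key}, of degree $k$, and compose $f$ with $[x_0^k:\dots:x_{n-1}^k:P]$. By Lemma~\ref{compose} we are reduced to the case where
\begin{equation}\label{e:zero}
\text{every branching disc of $(f,\xi)$ contains $0$.}
\end{equation}
Regularity of $o$ will not be needed again.

For $[x]\in\Pp^{n-1}$ and $s\in\Gi$, put $\lambda([x],s)=[x:B(0,s+\val x)]$. Extend $\lambda$ canonically to $\std{\Pp^{n-1}}\times\Gi$. After the first segment, the trajectory of $[x:y]\ne o$ is
\begin{equation}\label{e:rest}
t\longmapsto\lambda\bigl(\sigma(t,[x]),\ \val y-\val x\bigr),\qquad t\in I_{n-1}.
\end{equation}
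In particular $S_n=\{o\}\cup\lambda(S_{n-1}\times\Gi)$.

A point $[x:y]$ over $\Uu'$, scaled so that some $x_i=1$, realizes $\lambda(p,s)$ exactly when the following holds: $[x]\models p$, $\val y-\val x=s$, and, if $s<\infty$, a unit multiple of $y$ by an element of $\Uu$ has residue transcendental over the residue field of $\Uu(x)$. The last condition depends only on $\Uu(x)^\alg$. It is unchanged if $y$ is raised to a positive power or multiplied by a nonzero element of that field.

By a \emph{Galois cover} $\pi:U\to\Pp^{n-1}$ we mean the normalization of $\Pp^{n-1}_F$ in a finite normal extension of its function field. It is a covering, and its automorphism group is transitive on each geometric fiber \cite[Chapter V, \S2]{Bou}.

\begin{lem}\label{galois}
There are a Galois cover $\pi:U\to\Pp^{n-1}$ and a tropical map $g$ on $V\times U$, defined over $F$, such that $g(\cdot,u)$ is injective on $f^{-1}(\lambda(\pi u,s))$ for all $u\in U$ and $s\in\Gi$.
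\end{lem}

\begin{proof}
For a given pair $(U,g)$, the set of $(a,s)\in\Pp^{n-1}\times\Gi$ such that injectivity holds for all $u$ above $a$ is $F$-definable, by Lemma~\ref{RR}. Any two pairs are dominated by a third. By compactness it suffices to treat one $(a,s)$.

By Lemma~\ref{rational}, finitely many forms with coefficients $c_j\in F(a)^\alg$ separate the points above $\lambda(a,s)$. Choose a monic polynomial over $F(a)$ vanishing at all the $c_j$. Lift it to a monic polynomial over the local ring of $\Pp^{n-1}_F$ at $a$, and let $U$ be the normalization in a splitting field. The roots $\rho_i$ are regular at every $u$ above $a$, since $U$ is normal, and each $c_j$ is one of the $\rho_i(u)$.

Consider the finitely many forms $P_u$ of the relevant degrees whose coefficients are chosen among the $\rho_i(u)$. The functions $(v,u)\mapsto\tv{P_u}(v)$, extended by $0$ where undefined, are $F$-definable. For every $u$ above $a$ they separate the fiber. By Lemma~\ref{factor} they factor through a tropical map $g$ over $F$.
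\end{proof}

Fix such $U$ and $g$, and include $\xi$ among the coordinates of $g$. Let $\tilde\lambda(\cdot,s):\std U\to\std{\Pp^n\times U}$ be the canonical extension of $u\mapsto(\lambda(\pi u,s),u)$. It is continuous. Indeed, over the chart $x_i=1$, a function $\sum a_jy^j$ with $a_j$ regular on $U$ has valuation $\min_j\bigl(\val a_j(p)+j(s+\val x(p))\bigr)$ at $\tilde\lambda(p,s)$. Put
\[
\Lambda(p,s)=(f\times\mathrm{id})^{-1}\bigl(\tilde\lambda(p,s)\bigr)\subset\std{V\times U}.
\]
By the description of the realizations of $\lambda$, a pair $(v,u)$ over $\Uu'$ with $f(v)=[x:y]$ realizes a point of $\Lambda(p,s)$ if and only if
\[
u\models p,\qquad \pi u=[x],\qquad f(v)\models\lambda(\pi p,s).
\]
So $\Lambda(p,s)$ projects onto $f^{-1}(\lambda(\pi p,s))$.

By Lemma~\ref{factor}, choose a tropical map $\xi'$ on $U$ over $F$ such that $g(\Lambda(u,s))$ depends only on $\xi'(u)$ and $s$. Then for all $p\in\std U$:
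\begin{equation}\label{e:trivial}
\text{$g$ is injective on $\Lambda(p,s)$, and $g(\Lambda(p,s))$ depends only on $\xi'(p)$ and $s$.}
\end{equation}
Both statements follow by transfer from simple points. For the first, note that injectivity means that, for every tropical $g'$, the finite set $(g,g')(\Lambda(p,s))$ is the graph of a function.

\subsection{Lifting the homotopy of the base}\label{ss:base}

By induction there is a finite endomorphism $\phi'=[Q(x)]$ of $\Pp^{n-1}$ over $F$ such that $\phi'\pi$ is adapted to $\xi'$. Let $d\ge1$ be the degree of the forms $Q$, and let $H'$ be the lifted homotopy on $U$. Put
\[
\phi[x:y]=[Q(x):y^d],\qquad\Phi=\phi f,\qquad\kappa[x]=\val Q(x)-d\val x .
\]
The function $\kappa$ is finite and continuous on $\std{\Pp^{n-1}}$. The description of the realizations of $\lambda$ gives
\begin{equation}\label{e:pre}
\phi^{-1}(\lambda(\bar p,\bar s))=\{\lambda(p,s):\phi'(p)=\bar p,\ ds=\bar s+\kappa(p)\}.
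\end{equation}

We need $\kappa\pi$ to be constant along $H'$. Since $\kappa$ depends on $\phi'$, it cannot be included in $\xi'$ beforehand. We therefore carry one more assertion through the induction. For a finite endomorphism $\psi$ of a projective space, given by a tuple of forms $\Psi$, put $\kappa_\psi(z)=\val\Psi(z)-\deg\Psi\cdot\val z$. Call $\psi$ \emph{integral} if the forms can be chosen over $F$ so that $\kappa_\psi=0$. Integral morphisms are closed under composition. We prove Theorem~\ref{adapted} in the following form.

\begin{quote}
$(\dagger)$ The morphism $\phi$ can be chosen so that, in addition, $\kappa_\phi\circ f$ is constant along the lifts of the trajectories of simple points.
\end{quote}

For $n=0$ this is empty. For a composite one has
\begin{equation}\label{e:kappa}
\kappa_{\psi_2\psi_1}=\kappa_{\psi_2}\circ\psi_1+\deg\Psi_2\cdot\kappa_{\psi_1}.
\end{equation}
Let us check that the reduction to \eqref{e:zero} is compatible with $(\dagger)$. It used two morphisms, $\psi_1$ from Lemma~\ref{center} and $\psi_2=[x_0^k:\dots:x_{n-1}^k:P]$.

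The morphism $\psi_1$ can be taken integral. If $F$ is infinite, so is $F\cap\Oo$. There is then a regular point $[a:1]$ with $a\in(F\cap\Oo)^n$, and we take $\psi_1=[x-ay:y]$. If $F$ is finite, it is trivially valued, and every finite endomorphism over $F$ is integral.

For $\psi_2$, let $f$ denote the covering before composition, and let $\xi^+$ consist of $\xi$ and of the function $\kappa_{\psi_2}\circ f$. The latter is continuous and definable. The definition of branching, and Lemma~\ref{compose} with its proof, make sense for $\xi^+$. We claim that $P(x,\cdot)$ still has a zero in every branching disc of $(f,\xi^+)$, provided $P$ is divisible by $y$, as we may assume. Indeed, suppose that $b$ contains no zero of $P(x,\cdot)$. Then $\val y$ and $\val P(x,y)$ are constant on $b$ and on slightly larger discs, and hence so is
\[
\kappa_{\psi_2}=\min(k\val x,\val P(x,y))-k\min(\val x,\val y).
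\]
More precisely, the tropical functions $\tv{x_i}$ and $\tv P$, which determine $\kappa_{\psi_2}$, are constant there. So we may enlarge $\xi$ by the pullbacks under $f$ of these functions before applying Lemma~\ref{compose}. The enlarged $\xi$ is tropical, it determines $\kappa_{\psi_2}\circ f$, and \eqref{e:zero} holds for it. By \eqref{e:kappa}, assertion $(\dagger)$ for the new pair $(f,\xi)$ implies it for the original pair. We understand that this enlargement was made before $U$, $g$ and $\xi'$ were chosen.

By $(\dagger)$ in dimension $n-1$, we now choose $\phi'$ so that $\kappa\pi$ is constant along $H'$. We verify the conditions of Definition~\ref{d:adapted} for $\Phi$, and then $(\dagger)$.

\smallskip\noindent\emph{The first segment.}
By \eqref{e:zero} and Lemma~\ref{compose}, every branching disc of $(\Phi,\xi)$ contains $0$. So (a) and (b) hold on the first segment, by Lemma~\ref{first}.

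\smallskip\noindent\emph{Lifts of the remaining segments.}
The trajectory of $o$ is constant. By \eqref{e:rest}, it remains to consider a path $c(t)=\lambda(\sigma(t,a),\bar s)$ on $I_{n-1}$, with $a\in\Pp^{n-1}$ simple. Take $u\in U$ with $\phi'\pi(u)=a$, define $s$ by $ds=\bar s+\kappa(\pi u)$, and take $q\in\Lambda(u,s)$. Since $H'$ preserves $\xi'$, by \eqref{e:trivial} there is for each $t$ a unique point
\[
\tilde\gamma_q(t)\in\Lambda(H'(t,u),s)\qquad\text{with}\qquad g(\tilde\gamma_q(t))=g(q).
\]
By Lemma~\ref{proper}(3), applied to $f\times\mathrm{id}$, this is a path. Let $\gamma_q$ be its projection to $\std V$. As $\xi$ is part of $g$, it is constant along $\gamma_q$. As $\kappa\pi$ is constant along $H'$, formula \eqref{e:pre} shows that $\gamma_q$ lifts $c$. The points $H'(t,u)$ exhaust the fiber of $\phi'\pi$ above $\sigma(t,a)$. So by \eqref{e:pre} and \eqref{e:trivial}, the finitely many $\gamma_q(t)$ exhaust $\Phi^{-1}(c(t))$.

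\smallskip\noindent\emph{Confluence.}
Suppose $\gamma_{q_1}(t)=\gamma_{q_2}(t)$, where $q_i\in\Lambda(u_i,s_i)$. Realize this type by $v$, and extend $v$ to realizations $(v,w_i)$ of $\tilde\gamma_{q_i}(t)$. From $f(v)$ we read off $s_1=s_2=:s$ and $\pi w_1=\pi w_2$. So $w_2=\theta w_1$ for an automorphism $\theta$ of the Galois cover, and $\theta\tilde\gamma_{q_1}(t)=\tilde\gamma_{q_2}(t)$.

The paths $\theta H'(\cdot,u_1)$ and $H'(\cdot,u_2)$ lift the same trajectory and meet at time $t$. By Lemma~\ref{unique} and confluence they agree from then on. For $t'\succeq t$, the point $\theta\tilde\gamma_{q_1}(t')$ thus lies in $\Lambda(H'(t',u_2),s)$. By \eqref{e:trivial}, $g$ takes finitely many values on this path, so it is constant and equal to $g(q_2)$. Hence $\theta\tilde\gamma_{q_1}(t')=\tilde\gamma_{q_2}(t')$, and $\gamma_{q_1}(t')=\gamma_{q_2}(t')$. This proves (a).

\smallskip\noindent\emph{Definability.}
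Let $v\in V$ with $f(v)\ne o$, and let $v_0$ be the end of its lift over the first segment. By \eqref{e:pre}, $f(v_0)=\lambda(a_0,s)$ with $a_0$ simple, and $(a_0,s)$ is an $F$-definable function of $v$. For any $u$ above $a_0$, the lift continues as $\gamma_q$ with $q=(v_0,u)$. This path is pro-definable over $F$ uniformly in $(v,u)$, by the formula in Lemma~\ref{proper}(3). It does not depend on $u$, by (a). This proves (b).

\smallskip\noindent\emph{The skeleton.}
Let $\tau'$ be a tropical map over $F^\alg$ which is injective on $\Sigma'=(\phi'\pi)^{-1}(S_{n-1})$. For $v$ with $f(v)=[x:y]\ne o$, consider the nonempty finite set
\[
D_v=\{(\val y-\val x,\ \tau'(u),\ g(v,u)):\pi u=[x]\}.
\]
Suppose that $v$ realizes a point of $\Phi^{-1}(S_n)$. By \eqref{e:pre}, each such $(v,u)$ realizes a point of some $\Lambda(p,s)$ with $p\in\Sigma'$. The corresponding triple determines $s$, then $p$, and then this point, by \eqref{e:trivial}. So $D_v$ determines the type of $v$. By Lemma~\ref{factor}, $D_v$ depends only on a tropical map over $F^\alg$. Adding the $\tv{x_i}\circ f$, and forms separating the finite set $f^{-1}(o)$, we obtain (c).

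\smallskip\noindent\emph{Assertion $(\dagger)$.}
At a point $[x:y]\ne o$, with $s=\val y-\val x$, we have
\[
\kappa_\phi=\min(\kappa[x],ds)-d\min(0,s).
\]
Along a lift of the first segment, $\phi'[x]$ is a fixed simple point. So $[x]$ lies in a finite set, and the continuous function $\kappa[x]$ is constant. Along the $\gamma_q$ it is constant by the choice of $\phi'$. Finally $ds-\kappa[x]=\val y^d-\val Q(x)$ is constant along every lift, because $\sigma$ preserves the valuations of the coordinates. So $s$ and $\kappa_\phi\circ f$ are constant too. This completes the induction and the proof of Theorem~\ref{adapted}. \qed

\subsection{End of the proof}\label{ss:end}

We deduce Theorem~\ref{main}. Let $n=\dim V$. As $F$ is perfect we may take $G$ reduced. The quotient $V/G$ is quasi-projective, and a projective closure of it has a finite morphism to $\Pp^n$. So there is a $G$-invariant quasi-finite morphism $f:V\to\Pp^n$.

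This morphism extends to a covering. By Zariski's main theorem, $V$ is open in a variety $\bar V$ finite over $\Pp^n$. For large $k$, $\bar V$ is closed in the total space of a sum of copies of $\Oo_{\Pp^n}(k)$. Each fiber coordinate satisfies on $\bar V$ a monic homogeneous equation whose coefficients are forms on $\Pp^n$. These equations define a finite flat scheme over $\Pp^n$. Its reduction is a covering $f:V^+\to\Pp^n$ containing $V$ as a locally closed subvariety. We do not need $G$ to act on $V^+$.

Let $\bar W_i$ be the closure of $W_i$ in $V^+$. By Lemma~\ref{factor}, there is a tropical map $\xi$ on $V^+$ over $F$ such that $\xi(v)$ determines whether $v$ lies in $V$ and in each $\bar W_i$, as well as the fiber $X_v\subset\Gi^\ell$ and the functions $\xi_i(v,\cdot)$. Theorem~\ref{adapted} gives $\Phi=\phi f$ adapted to $\xi$. Let $H$ and $\Sigma$ be as in Proposition~\ref{continuity}, and put
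\[
h(t,(q,\alpha))=(H(t,q),\alpha),\qquad\Upsilon=\std X\cap(\Sigma\times\Gi^\ell).
\]
Since $H$ preserves $\xi$, this is a deformation retraction of $\std X$ onto $\Upsilon$ satisfying (1). Property (4) follows from \eqref{e:semiH}. If $(q,\alpha)\in\Upsilon$, write $q=H(e_I,v)$ with $v$ simple. Then $\xi(v)=\xi(q)$, so $(v,\alpha)\in X$, which gives (6). The embedding $\rho$ of $\Sigma$ identifies $\Upsilon$ with the $A$-definable set $\{(\rho H(e_I,v),\alpha):(v,\alpha)\in X\}$. So $\Upsilon$ has the required form.

\smallskip\noindent\emph{Property} (2). Let $v\in V$ and $\theta\in G$. The path $H(\cdot,v)$ lies in $\std V$, and $\theta H(\cdot,v)$ lifts the same trajectory. By Lemma~\ref{unique} it equals $H(\cdot,\theta v)$. This identity passes to the canonical extension.

\smallskip\noindent\emph{Property} (3). Let $Y\subset V^+$ be Zariski closed, and suppose that the path $H(\cdot,q)$ meets $\std Y$. We must show that it starts there. The times at which it lies in $\std Y$ form a closed definable set; let $t_0$ be the first. Let $Y_0\subset Y$ be the Zariski closure of $H(t_0,q)$. For reasons of dimension, $Y_0$ is an irreducible component of $Y_1=\Phi^{-1}(\Phi(Y_0))$, and $H(t_0,q)$ lies on no other component. By \eqref{e:sigma}, a form vanishing at some time on a trajectory vanishes at all earlier times. So $H(t,q)\in\std{Y_1}$ for $t\preceq t_0$. By continuity $H(t,q)\in\std{Y_0}$ for such $t$ near $t_0$. Hence $t_0=i_I$.

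\smallskip\noindent\emph{Property} (5). Equality of the transcendence degree and the residual transcendence degree is insensitive to algebraic extensions, and is preserved by Gauss extensions with parameters in $\G$. It passes to subextensions, since both degrees are additive in towers and the second never exceeds the first. So if $q$ is strongly stably dominated, then so are, in turn, $\Phi(q)$, $\sigma(t,\Phi(q))$ and $H(t,q)$.

\smallskip\noindent\emph{Property} (7). As $H$ preserves the stable completion of $\bar W_i$, the closed set $\Phi(\bar W_i)$ contains with each point $a$ the Zariski closure of $\sigma(e_I,a)$. This closure is the smallest coordinate subspace containing $a$. Being irreducible, $\Phi(\bar W_i)$ is therefore a coordinate subspace $\Pp^m$, with $m=\dim W_i$. Thus $\bar W_i\to\Pp^m$ is a covering, and $\Sigma\cap\std{\bar W_i}$ is the full preimage of $S_m$ under it. By Lemma~\ref{open}, this preimage maps to $S_m$ by an open definable map with finite fibers. Since $S_m$ has pure dimension $m$, so does the preimage. The same is then true of its open subset $\Upsilon\cap\std{W_i}$, which is nonempty because it contains $H(e_I,W_i)$.

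\smallskip
This completes the proof of Theorem~\ref{main}. \qed

\end{document}
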